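\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Finite extensions and uniform measure equivalence]{Acylindrical hyperbolicity under finite extensions and uniform measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a group with an acylindrically hyperbolic subgroup of finite index is itself acylindrically hyperbolic, answering a question of Minasyan and Osin. We also show that for finitely generated groups this property is invariant under uniform measure equivalence. Both results come from a method for averaging projection systems.
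\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many of the properties which separate rank 1 lattices from those of higher rank are consequences of a single one.

\begin{defn}
An isometric action of a group $G$ on a metric space is {\bf acylindrical} if for every $r$ there are $s,n$ such that, given any two points at distance at least $s$, at most $n$ elements of $G$ move both by at most $r$. The group $G$ is {\bf acylindrically hyperbolic} if it is not virtually cyclic and it acts acylindrically, with unbounded orbits, on a geodesic hyperbolic space.
\end{defn}

See \cite{os} for equivalent definitions. In \cite{bu} Button studies rank 1 phenomena for groups of positive deficiency and for 1-relator groups. Two of these phenomena are acylindrical hyperbolicity and infinite dimensional second bounded cohomology. He uses both in virtual form, pointing out that neither was known to pass from a finite index subgroup to the whole group.

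This is a basic gap in the theory, since the rank of a lattice depends only on the ambient group. We would hope that a rank 1 phenomenon is unaffected by commensurability, and even by exchanging one uniform lattice for another. Invariance of acylindrical hyperbolicity under commensurability was stated in \cite[Lemma 3.9]{mo}. However the proof was withdrawn in \cite{moe}, where the problem is posed as Question 2. We answer it for all groups.

\begin{thm}\label{intfi} (see Theorem \ref{fi})
If a group $G$ has an acylindrically hyperbolic subgroup of finite index then $G$ is acylindrically hyperbolic.
\end{thm}

Together with \cite[Lemma 1]{moe}, this shows that acylindrical hyperbolicity is invariant under commensurability up to finite kernels. In particular ``virtually acylindrically hyperbolic'' may be replaced by ``acylindrically hyperbolic'' throughout \cite[Section 7]{bu}.

Our method does not need the two groups to have any subgroup in common. The following relation was studied in \cite{sh}.

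\begin{defn}\label{ume}
Finitely generated groups $G$ and $\Gamma$ are {\bf uniformly measure equivalent} if they have commuting free measure preserving actions on a standard measure space $\Sigma$ with the following property. There are fundamental domains $U$ for $\Gamma$ and $V$ for $G$, of finite positive measure, such that every $(G\times\Gamma)$-translate of $U$ or of $V$ is covered both by finitely many $\Gamma$-translates of $U$ and by finitely many $G$-translates of $V$.
\end{defn}

\begin{thm}\label{intume} (see Theorem \ref{umethm})
Acylindrical hyperbolicity of finitely generated groups is invariant under uniform measure equivalence.
\end{thm}

\begin{cor}\label{intlat} (see Corollary \ref{lat})
Suppose that the finitely generated groups $G$ and $\Gamma$\\
$\bullet$ either are uniform lattices in the same locally compact second countable group\\
$\bullet$ or act properly and cocompactly by isometries on the same proper geodesic space.\\
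Then $G$ is acylindrically hyperbolic if and only if $\Gamma$ is.
\end{cor}

In each of these results, the group which is shown to be acylindrically hyperbolic thereby has an infinite dimensional space of homogeneous quasimorphisms \cite[Theorem 8.3]{os}. So it has infinite dimensional second bounded cohomology and is not boundedly generated \cite[Proposition 6.2]{bu}. We do not settle whether infinite dimensional second bounded cohomology, with no further hypothesis, passes to finite extensions.

Theorem \ref{intfi} was proved in \cite[Lemma 6]{moe} when the subgroup is normal and has a largest acylindrically hyperbolic structure, which is then preserved by $G$. Invariance under quasi-isometry and under measure equivalence was asked about in \cite[Section 9]{dgo}. Uniform measure equivalence implies both relations, and we make no claim about either one alone. The closest results to Theorem \ref{intume} are those of \cite{ghps}, on groups quasi-isometric to certain hierarchically hyperbolic spaces, and the measure equivalence invariance of the non-vanishing of $H^2_b(G,\ell^2G)$ in \cite{ms}.

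The difficulty in both theorems is that we have many actions on hyperbolic spaces, permuted by $G$, and no reason to prefer one. Each gives a system of projections in the sense of Bestvina, Bromberg and Fujiwara \cite{bbf}. The average of these systems is $G$-invariant but it fails the Behrstock inequality. We record each system by words in a free group. We then show that a failure of the Behrstock inequality in a mixture of such records allows us to shorten the mixture without increasing its defect. Nearly shortest mixtures therefore converge to a genuine projection system. The shortening move was suggested by Delzant's collapse of tracks \cite{de}, and the use of minimality is in the spirit of Dunwoody \cite{du}.

Section 2 collects what we need on projection systems and Section 3 turns them into words. The averaging theorem is in Section 4 and we apply it to finite extensions in Section 5. For uniform measure equivalence we first need a suitable element of $G$. This is found by a random walk in Section 6, and the proof is completed in Section 7.

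\section{Projection systems}

\begin{defn}
A {\bf projection system} with constant $\theta\geq1$ on a set $\Omega$ consists of a pseudometric $d_p$ on $\Omega\setminus\{p\}$ for each $p\in\Omega$, such that for all distinct $x,y\in\Omega$:\\
(P1) if $p\neq x,y$ and $d_p(x,y)>\theta$ then $d_y(x,p)=0$;\\
(P2) only finitely many $p$ have $d_p(x,y)>\theta$.\\
It is {\bf integral}, with {\bf alphabet} $S\subseteq\Omega$, if $d_p(x,y)=|\pi_p(x)-\pi_p(y)|$ for given functions $\pi_p:\Omega\setminus\{p\}\to\Z$ which vanish for $p\notin S$.
\end{defn}

These conditions imply the strong projection axioms of \cite{bbfs}. Put
\[I(x,y)=\{p\neq x,y: d_p(x,y)>3\theta\},\]
with $I(x,x)$ empty. The {\bf projection complex} is the graph with vertex set $\Omega$ in which distinct $x,y$ are adjacent when $I(x,y)$ is empty.

\begin{prop}\label{bbfs} (\cite{bbfs})\\
(i) (Lemma 2.2, Proposition 2.3) The set $I(x,y)\cup\{x,y\}$ has a total order, running from $x$ to $y$ and reversed on exchanging $x$ and $y$, in which $p<q$ implies $d_p(q,y)=d_q(x,p)=0$.\\
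(ii) (Lemma 2.4) If $p_0,\ldots,p_k$ has distinct consecutive terms and $d_{p_i}(p_{i-1},p_{i+1})>3\theta$ for $0<i<k$, then $p_1,\ldots,p_{k-1}$ are distinct elements of $I(p_0,p_k)$.\\
(iii) (Theorem 3.5, Corollary 3.7) The projection complex is a quasi-tree. Its metric satisfies $|I(x,y)|/2\leq d(x,y)\leq|I(x,y)|+1$.\\
(iv) (Theorem 3.9) If a group preserves the system, and the common stabilisers of pairs of distinct points are finite of bounded order, then it acts acylindrically on the projection complex.
\end{prop}

Call an infinite sequence satisfying the hypothesis of (ii) a {\bf ray}. We obtain at once:

\begin{cor}\label{crit}
Suppose that $G$ acts transitively on $\Omega$ as in (iv) and that there is a ray. Then $G$ acts acylindrically on the projection complex with unbounded orbits, so it is acylindrically hyperbolic or virtually cyclic.
\end{cor}

Given distinct $x,y,z$, call $p\in I(x,y)$ {\bf central} if $p=z$, or if $d_p(x,z)$ and $d_p(y,z)$ are both non-zero. The next lemma is a form of \cite[Lemma 3.6]{bbfs}.

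\begin{lemma}\label{central}
At most two elements of $I(x,y)$ are central.
\end{lemma}
\begin{proof}
Take $p<q<r$ in $I(x,y)$. If $q=z$ then $d_p(z,y)=0$. Otherwise, by symmetry, we may assume $d_q(x,z)>\theta$. As $d_q(x,p)=0$, we get $p\neq z$ and $d_q(p,z)>\theta$. Hence $d_p(z,q)=0$, and again $d_p(z,y)=0$. So the three elements are not all central.
\end{proof}

Our systems come from the following standard construction. We say that a group {\bf acts on the lines over} $\Omega$ if it acts on $\Omega\times\Z$ by maps
\begin{equation}\label{lines}
g(p,t)=(gp,\ \sigma(g,p)t+c(g,p)),\qquad \sigma(g,p)=\pm1.
\end{equation}
An integral system is {\bf invariant} if $S$ is invariant and $g(p,\pi_p(x))=(gp,\pi_{gp}(gx))$ for $p\in S$.

\begin{lemma}\label{std}
Let $A_x$, for $x\in\Omega$, be non-empty uniformly quasiconvex sets of vertices in a hyperbolic graph, and let $S\subseteq\Omega$. Suppose that the $A_p$ with $p\in S$ have coordinates $A_p\to\Z$, which are uniform quasi-isometric embeddings and may be multivalued. Suppose also that for $p\in S$ and $x\neq p$, the nearest point projection of $A_x$ to $A_p$ has diameter at most $B$.

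Then there is an integral projection system with alphabet $S$ and constant $\theta=C(B+1)$, such that $\pi_p(x)$ is within $\theta$ of twice the coordinate of every point of this projection. Here $C$ is any sufficiently large number, depending only on the hyperbolicity, quasiconvexity and quasi-isometry constants. The construction is canonical, so it respects all symmetries of the data (with $c$ doubled in (\ref{lines})).
\end{lemma}
\begin{proof}
Let $\Pi_p(x)\subset2\Z$ be the set of doubled coordinates of the projection, or $\{0\}$ if $p\notin S$. Let $d'_p(x,y)$ be the diameter of $\Pi_p(x)\cup\Pi_p(y)$. If $d'_p(x,y)$ exceeds a large multiple of $B+1$, then every geodesic from $A_x$ to $A_y$ stays uniformly close to $A_p$ along a segment of comparable length.

When $y\in S$, apply this to a geodesic from $a\in A_x$ to a nearest point $b\in A_y$. All points of this geodesic project close to $b$, so $d'_y(x,p)=O(B+1)$. Next apply it to one fixed geodesic from $A_x$ to $A_y$. The segments belonging to different $p$ overlap in length $O(B+1)$, so there are finitely many such $p$. These are the axioms of \cite{bbf}, with a constant $\theta_0=O(B+1)$.

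By \cite[Theorem 4.1 and Lemma 4.13]{bbfs} we can canonically replace each $\Pi_p(x)$ by a subset of $2\Z$ in its $\theta_0$-neighbourhood, in such a way that $d'_p(x,y)>11\theta_0$ implies $\Pi_y(x)=\Pi_y(p)$. Let $\pi_p(x)$ be the midpoint of the least and greatest elements of the new set.
\end{proof}

\section{Labellings by words}

Let $F$ be the free group on $\Omega$ and let $e_p(w)$ be the exponent sum of $p$ in $w$. Write $\|w\|$ for the least number of conjugates of letters $p^{\pm1}$ whose product is $w$. Equivalently, starting from any word representing $w$, it is the least number of letters whose deletion leaves a freely trivial word (see \cite{bgkm}). This norm is conjugation invariant and $\sum_p|e_p(w)|\leq\|w\|$.

\begin{defn}
A {\bf labelling} $Q$ consists of an {\bf alphabet} $S\subseteq\Omega$ and elements $Q(x,y)\in\langle S\rangle\leq F$ for $x,y\in\Omega$, with $Q(x,x)=1$ and $Q(y,x)=Q(x,y)^{-1}$. A {\bf triangle} is a triple $\tau=(x,y,z)$ of distinct points, and we put
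\[\partial Q(\tau)=Q(x,y)Q(y,z)Q(z,x).\]
\end{defn}

An action (\ref{lines}) on the lines gives an action on labellings. Let $g_*$ be the automorphism of $F$ sending $p$ to $(gp)^{\sigma(g,p)}$. Then $gQ$ has alphabet $gS$ and
\[(gQ)(gx,gy)=(gx)^{c(g,x)}\,g_*(Q(x,y))\,(gy)^{-c(g,y)},\]
where the first factor is omitted if $x\notin S$ and the last if $y\notin S$.

An integral projection system defines a labelling with the same alphabet. If $I(x,y)=\{p_1<\cdots<p_k\}$, we set
\begin{equation}\label{lab}
Q(x,y)=x^{\pi_x(y)}\Big(\prod_{i=1}^k p_i^{\,\pi_{p_i}(y)-\pi_{p_i}(x)}\Big)y^{-\pi_y(x)}.
\end{equation}
This is invariant if the system is.

\begin{lemma}\label{start}
The labelling (\ref{lab}) has $\|\partial Q(\tau)\|\leq45\theta$ for every triangle $\tau$.
\end{lemma}
\begin{proof}
Go around $\tau=(x,y,z)$, listing the ordered sets $I$ along its sides. We claim that no two vertices alternate as $p,q,p,q$ in this cyclic list.

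If they do, each lies on at least two of the closed sides. So we may assume that $p<q$ on the side from $x$ to $y$, which gives $\pi_p(q)=\pi_p(y)$ and $\pi_q(p)=\pi_q(x)$. Moreover $p$ occurs before $q$ in the rest of the list. There are three cases.

If these two occurrences are on the side from $y$ to $z$, then $p\in I(y,z)$ and $\pi_p(q)=\pi_p(z)$. This gives $d_p(y,z)=0$, which is absurd. The side from $z$ to $x$ is symmetrical. In the remaining case $p\in I(y,z)$ and $q\in I(z,x)$. Then $d_p(q,z)=d_p(y,z)>\theta$, so $\pi_q(z)=\pi_q(p)=\pi_q(x)$, which is absurd again.

In a cyclic word with no alternation, some letter has all its occurrences consecutive. Deleting such letters in turn shows that $\|\partial Q(\tau)\|=\sum_p|e_p(\partial Q(\tau))|$.

Now the three differences of the values of $\pi_p$ around $\tau$ add up to zero, and we have omitted only differences of size at most $3\theta$. So each corner of $\tau$ contributes at most $3\theta$. Any other $p$ contributes at most $6\theta$, and contributes nothing unless it is central on some side. By Lemma \ref{central} the total is at most $9\theta+36\theta$.
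\end{proof}

We now define three operations on arbitrary labellings. For $x\neq y$ we can write uniquely
\[Q(x,y)=x^a\,p_1^{n_1}\cdots p_k^{n_k}\,y^b,\]
where all $n_i\neq0$ and consecutive terms of $x,p_1,\ldots,p_k,y$ are distinct. We call this sequence the {\bf path} of $Q$ from $x$ to $y$. The path is {\bf straight} if $k=0$.\\
$\bullet$ The {\bf restriction} of $Q$ to $T\subseteq\Omega$ has alphabet $S\cap T$ and is obtained by killing all generators outside $T$.\\
$\bullet$ The {\bf shrinking} $RQ$ has alphabet $S$. It is obtained by moving each $n_i$ one step towards zero, leaving $a$ and $b$ alone.\\
$\bullet$ If $P$ is another labelling, its {\bf rerouting} $Q*P$ has the alphabet of $P$, and
\[(Q*P)(x,y)=P(x,p_1)P(p_1,p_2)\cdots P(p_k,y).\]
All three operations are equivariant for the action on labellings.

The {\bf area} of a closed path in the complete graph on $\Omega$ is the least number of conjugates of triangles whose product is that path, up to backtracking. A closed path of length $n\geq2$ has area at most $n-2$. Let $\Area(Q,\tau)$ be the area of the closed path formed by the three paths of $Q$ around $\tau$. It equals 1 if all three are straight. The element $\partial(Q*P)(\tau)$ is a product of $\Area(Q,\tau)$ conjugates of elements $\partial P(\tau')$, where the triangles $\tau'$ depend only on $Q$ and $\tau$.

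The next inequality says that shrinking one labelling pays for rerouting another along it.

\begin{lemma}\label{key}
For every labelling $Q$ and triangle $\tau$,
\[\|\partial(RQ)(\tau)\|+\Area(Q,\tau)\leq\|\partial Q(\tau)\|+1.\]
\end{lemma}
\begin{proof}
Let $v_1,\ldots,v_n$ be the vertices of the closed path. Then $\partial Q(\tau)$ is conjugate to a word $W=v_1^{m_1}\cdots v_n^{m_n}$. Three of these syllables sit at the corners of $\tau$, and only these can have exponent zero.

Delete $\|W\|$ letters so as to leave a trivial word. The remaining letters can be matched in inverse pairs by disjoint chords of a disc. Join two syllables when a chord runs between them, and let $B_1,\ldots,B_c$ be the connected components. They form a non-crossing partition of $\{1,\ldots,n\}$. As $v_i$ is constant on each block, no block contains two cyclically consecutive indices.

Identifying each block to a point turns the $n$-cycle into a tree-like union of $n-c+1$ cycles, each of length at least 2. Therefore
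\[\Area(Q,\tau)\leq n-2(n-c+1)=\sum_j(2-|B_j|)-2.\]

Now remove one letter from every non-empty syllable. If $B_j$ is a single non-empty syllable, we remove a letter which was to be deleted anyway. This lowers our bound on the norm by 1. If $|B_j|\geq2$, we remove a matched pair at no cost, and the other $|B_j|-2$ removals cost at most 1 each. Thus each block costs at most $|B_j|-2$, except that an empty syllable costs 1 more than this. Finally restore the letter removed from each non-empty corner, at cost at most 1 each. The resulting word is conjugate to $\partial(RQ)(\tau)$, so
\[\|\partial(RQ)(\tau)\|\leq\|W\|+\sum_j(|B_j|-2)+3.\]
Add the two inequalities.
\end{proof}

\section{Averaging}

In this section $G$ is any group acting on the lines over a set $\Omega$. We regard labellings as points of $\{0,1\}^\Omega\times F^{\Omega\times\Omega}$, where $F$ is discrete. Our three operations are continuous.

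\begin{defn}
A {\bf mixture} is a finite $G$-invariant Radon measure $\nu$ on the space of labellings, with compact support. Thus each $Q(x,y)$ takes finitely many values on the support. We do not require $\nu$ to have total mass 1.

It has {\bf weight} $w$ if $\nu\{p\in S\}=w$ for all $p\in\Omega$. It has {\bf defect} at most $D$ if $\int\|\partial Q(\tau)\|\,d\nu\leq D$ for all $\tau$. A pair $(x,y)$ is {\bf straight} for $\nu$ if the path from $x$ to $y$ is almost always straight.
\end{defn}

For distinct $p,x,y$ we put
\[\bar\pi_p(x)=\int e_p(Q(p,x))\,d\nu,\qquad m_p(x,y)=\int|e_p(Q(x,y))|\,d\nu.\]
The {\bf length} of the pair $(x,y)$ is the finite number $\ell(x,y)=\sum_{p\neq x,y}m_p(x,y)$. If $\nu$ has weight 1 then
\begin{equation}\label{equi}
\bar\pi_{gp}(gx)=\sigma(g,p)\bar\pi_p(x)+c(g,p).
\end{equation}
If $\nu$ has defect at most $D$, then taking the exponent sum of $p$ in $\partial Q(x,p,y)$ gives
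\begin{equation}\label{angle}
|\bar\pi_p(x)-\bar\pi_p(y)|\leq m_p(x,y)+D.
\end{equation}

\begin{thm}\label{avg}
Suppose that there is a mixture $\nu$ of weight 1 and defect at most $D$, where $D\geq1$. Then there is a $G$-invariant projection system $(d_p)$ on $\Omega$ with constant $D+1$ such that:\\
(i) if $g$ fixes $p$ and translates its line by $t$, then $d_p(x,gx)=|t|$ for all $x\neq p$;\\
(ii) if $(p,x)$ and $(p,y)$ are straight for $\nu$, then $d_p(x,y)=|\bar\pi_p(x)-\bar\pi_p(y)|$.
\end{thm}

The work is in the following lemma. The product $\alpha\beta$ in it measures a failure of (P1).

\begin{lemma}\label{improve}
Let $\nu$ be as in Theorem \ref{avg}, let $A\subseteq\Omega$ be finite and let $\tau=(x,y,z)$ be a triangle in $A$. Put
\[\alpha=m_z(x,y),\quad\beta=|\bar\pi_y(x)-\bar\pi_y(z)|,\quad L=1+\ell(x,y)+\ell(y,z)+\ell(z,x).\]
For any $\eta>0$ there is a mixture $\nu'$ of weight 1 and defect at most $D$ whose lengths satisfy $\ell'\leq\ell+\eta$ on all pairs in $A$, and
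\[\ell'(x,y)\leq\ell(x,y)-\frac{\alpha\beta}{16(D+L)}+\eta.\]
Every pair $(u,v)$ which is straight for $\nu$ is straight for $\nu'$, with the same value of $\bar\pi_u(v)$.
\end{lemma}
\begin{proof}
{\bf The construction.} Let $M$ be the mass of $\nu$. Consider the finitely many reduced words $Q(u,v)$ with $u,v\in A$ and $Q$ in the support of $\nu$. Let $K\geq1$ bound their lengths, and let $\Phi$ consist of $A$ and all the letters which occur in them. We take $\eps>0$ small and then $n$ large. Constants in $O(\cdot)$ will depend only on $\nu$, $D$ and $A$.

Choose $T\subseteq\Omega$ by including each point independently with probability $\eps$. Let $\kappa$ be the image of $\nu$ under restriction to this random set. It is a mixture of mass $M$ and weight $\eps$. Its defect is at most $\eps D$, since each conjugate of a letter survives with probability $\eps$.

Put $s=1/(2n\eps)$ and $D_j=\frac D2(1+\frac jn)$, so that $D_{j+1}=D_j+s\eps D$. Take $n\geq2$ large enough that $sKM\leq D/2$. Starting from $\nu_0=\nu/2$, define mixtures
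\begin{equation}\label{rec}
\nu_{j+1}=\Big(1-\frac{sKM}{D_j}\Big)\nu_j+\frac{s}{D_j}\sum_{k=0}^{K-1}(R^k\kappa)*\nu_j+s\,R^K\kappa .
\end{equation}
Here the operations are applied to measures by pushing forward, using the product measure for $*$. We will take $\nu'=\nu_n$. For a continuous function $f$ of a labelling, (\ref{rec}) says that $\int f\,d\nu_{j+1}-\int f\,d\nu_j$ equals
\begin{equation}\label{diff}
\frac{s}{D_j}\sum_{k<K}\iint\big[f((R^kQ)*P)-f(P)\big]\,d\nu_j(P)\,d\kappa(Q)+s\int f(R^KQ)\,d\kappa(Q).
\end{equation}

Each step therefore adds $s\eps=1/(2n)$ to the weight, so $\nu_n$ has weight 1. If $(u,v)$ is straight for $\nu$ then it is straight for $\kappa$, and neither shrinking nor rerouting changes its label. So it stays straight, and (\ref{diff}) shows that $\nu_n$ has the same $\bar\pi_u(v)$ as $\nu$.

{\bf The defect.} Adding up $K$ instances of Lemma \ref{key} gives, for every triangle $\tau'$,
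\begin{equation}\label{tele}
\sum_{k<K}\big(\Area(R^kQ,\tau')-1\big)+\|\partial(R^KQ)(\tau')\|\leq\|\partial Q(\tau')\|.
\end{equation}
Suppose that $\nu_j$ has defect at most $D_j$, as holds for $j=0$. Then for any $Q$,
\begin{equation}\label{fill}
\int\|\partial(Q*P)(\tau')\|\,d\nu_j(P)\leq D_j\Area(Q,\tau').
\end{equation}
By (\ref{rec}) and (\ref{tele}), the defect of $\nu_{j+1}$ is at most $D_j+s\eps D=D_{j+1}$. In particular $\nu_n$ has defect at most $D$.

{\bf The lengths.} Let $\ell_j$ be the length function of $\nu_j$ and let $u,v\in A$ be distinct. We apply (\ref{diff}) to $f(P)=\sum_{r\neq u,v}|e_r(P(u,v))|$. Rerouting along a path with $i$ interior vertices multiplies $P(u,v)$ by the label of a closed path of area at most $i$. It therefore raises $\int f\,d\nu_j$ by at most $iD_j$.

If $T$ misses $\Phi$ there is no contribution to (\ref{diff}). The event $|T\cap\Phi|\geq2$ has probability $O(\eps^2)$ and contributes $O(s\eps^2)$.

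Now suppose that $T\cap\Phi=\{p\}$, so that $Q(u,v)$ restricts to $p^e$ with $e=e_p(Q(u,v))$. If $p\in\{u,v\}$ there is again no contribution. Otherwise the path is $u,p,v$ for the first $|e|$ values of $k$ and is straight thereafter, and the word is trivial after $K$ shrinkings. We conclude that
\begin{equation}\label{len}
\ell_{j+1}(u,v)\leq\ell_j(u,v)+\frac1{2nD_j}\sum_{p\neq u,v}m_p(u,v)\,b_j(p)+O(\eps/n),
\end{equation}
where
\[b_j(p)=\int\sum_{r\neq u,v}|e_r(\partial P(u,p,v))|\,d\nu_j\leq D_j.\]
As $\ell_0=\ell/2$, summing over $j$ gives $\ell_n(u,v)\leq\ell(u,v)+O(\eps)$.

For the pair $(x,y)$ we can do better. Put
\[h(P)=\sum_{r\neq y}|e_r(\partial P(\tau))|,\qquad\Delta_j=D_j-\int h\,d\nu_j\geq0,\qquad\bar\Delta=\frac1n\sum_{j<n}\Delta_j.\]
When $(u,v)=(x,y)$ we have $b_j(z)\leq D_j-\Delta_j$. Since $D_j\leq D$, summing (\ref{len}) gives
\begin{equation}\label{gain}
\ell_n(x,y)\leq\ell(x,y)-\frac{\alpha\bar\Delta}{2D}+O(\eps).
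\end{equation}

{\bf A lower bound for $\bar\Delta$.} We apply (\ref{diff}) to $h$. If all three paths of $R^kQ$ around $\tau$ are straight, then rerouting does not change $h$ and the area is 1. Otherwise (\ref{fill}) gives
\[\int\big[h((R^kQ)*P)-h(P)\big]\,d\nu_j\leq D_j\big(\Area(R^kQ,\tau)-1\big)+\Delta_j.\]
Let $N(Q)$ be the number of $k<K$ for which this second case occurs. Dividing into cases according to $T\cap\Phi$ as before, we find for small $\eps$ that
\[\int N\,d\kappa\leq\eps(L-1)+O(\eps^2)\leq\eps L.\]

We also have $h(P)\leq\|\partial P(\tau)\|-|e_y(\partial P(\tau))|$. When $T\cap\Phi=\{y\}$, shrinking $K$ times makes the word on $(z,x)$ trivial and leaves the other two sides of $\tau$ unchanged. The exponent sum of $y$ around $\tau$ is then $e_y(Q(y,z))-e_y(Q(y,x))$. Hence
\[\int|e_y(\partial(R^KQ)(\tau))|\,d\kappa\geq\eps\beta-O(\eps^2).\]
Putting these estimates and (\ref{tele}) into (\ref{diff}) yields
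\[\int h\,d\nu_{j+1}\leq\int h\,d\nu_j+s\eps D-s\eps(\beta-O(\eps))+\frac{s\eps L}{D_j}\Delta_j.\]
As $s\eps=1/(2n)$ and $D_j\geq D/2$, this says that
\[\Delta_{j+1}\geq\Delta_j+\frac{\beta-O(\eps)}{2n}-\frac{L}{nD}\Delta_j.\]
Summing gives $\Delta_j\geq j\beta/(2n)-(L/D)\bar\Delta-O(\eps)$. On averaging over $j<n$ we get $(1+L/D)\bar\Delta\geq\beta/8-O(\eps)$. Substitute this into (\ref{gain}) and take $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{avg}]
Fix a non-empty finite set $A\subseteq\Omega$. Consider all mixtures $\mu$ of weight 1 and defect at most $D$ such that\\
$\bullet$ $\ell_\mu<\ell_\nu+1$ on all pairs in $A$, and\\
$\bullet$ all straight pairs $(u,v)$ of $\nu$ are straight for $\mu$, with the same $\bar\pi_u(v)$.\\
This collection contains $\nu$. Choose $\mu$ in it for which the sum of $\ell_\mu$ over the pairs in $A$ is within $1/|A|$ of the infimum. Let $d^A_p(x,y)=|\bar\pi_p(x)-\bar\pi_p(y)|$, computed using $\mu$.

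If we apply Lemma \ref{improve} to $\mu$ with small $\eta$, we stay in the collection. So for each triangle in $A$ we must have $\alpha\beta\leq16(D+L)/|A|$. Here $L$ is bounded in terms of $\nu$ and the triangle only. By (\ref{angle}), for distinct $x,y,z\in A$,
\[\big(d^A_z(x,y)-D\big)\,d^A_y(x,z)\leq\frac{16(D+L)}{|A|}\]
and
\[\sum_{p\neq x,y}\max\big(d_p^A(x,y)-D,0\big)\leq\ell_\nu(x,y)+1.\]

If $\Omega$ is infinite, let $d_p$ be the limit of $d_p^A$ along an ultrafilter on the finite subsets of $\Omega$ for which each point almost always lies in $A$. If $\Omega$ is finite, take $A=\Omega$ and let the tolerance $1/|A|$ tend to zero instead. The first inequality gives (P1). The second shows that the limits are finite and gives (P2). Invariance and (i) follow from (\ref{equi}), and (ii) holds for every $d^A_p$.
\end{proof}

\section{Finite extensions}

\begin{prop}\label{data}
Let $H$ be an acylindrically hyperbolic normal subgroup of finite index in $G$. Then $G$ acts on the lines over a set $\Omega$, with $|\Omega|\geq2$, in such a way that:\\
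(i) $G$ is transitive on $\Omega$, and has finitely many orbits and finite stabilisers on $\Omega\times\Z$;\\
(ii) each line is translated non-trivially by some element of $G$;\\
(iii) the common stabilisers of pairs of distinct points of $\Omega$ are finite of bounded order;\\
(iv) there is an $H$-invariant integral projection system on $\Omega$ whose alphabet is an $H$-orbit.
\end{prop}
\begin{proof}
By \cite[Theorems 1.1 and 1.2]{os}, $H$ acts acylindrically on a hyperbolic graph with a loxodromic element $a$. Let $E$ be the commensurator of $\langle a\rangle$ in $G$. Then $E\cap H$ is virtually cyclic by \cite[Lemma 6.5 and Corollary 6.6]{dgo}, and so $E$ is too. Put $\Omega=G/E$. Choose a proper isometric action of $E$ on $\Z$ and identify $G\times_E\Z$ with $\Omega\times\Z$. This gives (i) and (ii).

If $E\cap gEg^{-1}$ is infinite then $g$ commensurates $\langle a\rangle$, so $g\in E$. As the finite subgroups of $E$ have bounded order, (iii) follows.

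For (iv), let $S$ be the $H$-orbit of the coset $E$. For each $x\in\Omega$ choose, $H$-equivariantly, an orbit $A_x$ in the graph of the virtually cyclic group $\operatorname{Stab}_H(x)$. In an acylindrical action such an orbit is bounded or is a quasi-line. There are finitely many $H$-orbits in $\Omega$, so the $A_x$ are uniformly quasiconvex. For $p\in S$ the set $A_p$ is a quasi-line, and the orbit maps give it equivariant coordinates in the line over $p$.

By acylindricity, two of these quasi-lines which fellow travel for a sufficiently long distance have stabilisers with infinite intersection. So (iii) gives the bound $B$ needed in Lemma \ref{std}. Apply that lemma, replacing $c$ by $2c$ in the action on the lines.
\end{proof}

\begin{thm}\label{fi}
If $G$ has an acylindrically hyperbolic subgroup $H$ of finite index then $G$ is acylindrically hyperbolic.
\end{thm}
\begin{proof}
The property passes to finite index subgroups, so we may assume that $H$ is normal. Proposition \ref{data} and Lemma \ref{start} give an $H$-invariant labelling $Q$ with non-empty alphabet and with $\|\partial Q\|$ bounded. The sum of the point masses at $gQ$, for $gH\in G/H$, is a mixture of finite defect. As $G$ is transitive on $\Omega$, a multiple of it has weight 1.

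Theorem \ref{avg} now gives a $G$-invariant projection system. We build a ray, starting with any $p_0\neq p_1$. Given $p_{i-1}\neq p_i$, choose $g$ which fixes $p_i$ and translates its line by more than three times the constant of the system. Put $p_{i+1}=gp_{i-1}$ and use Theorem \ref{avg} (i). Since $G$ is not virtually cyclic, Corollary \ref{crit} completes the proof.
\end{proof}

\section{Random walks and couplings}

Now let $G$ and $\Gamma$ be uniformly measure equivalent, with $\Gamma$ acylindrically hyperbolic. We keep the notation of Definition \ref{ume}. Note that $G$ is non-amenable, as amenability is invariant under measure equivalence. Fix finite symmetric generating sets containing the identity.

For $\omega\in\Sigma$ define $\phi_\omega:G\to\Gamma$ by $g^{-1}\omega\in\phi_\omega(g)U$. Then
\[\phi_{\gamma\omega}(g)=\gamma\phi_\omega(g),\qquad\phi_{h\omega}(g)=\phi_\omega(h^{-1}g)\qquad(\gamma\in\Gamma,\ h\in G).\]
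The covering conditions show that the maps $\phi_\omega$ are uniformly Lipschitz. They also show that a bound on the distance between $\phi_\omega(g)$ and $\phi_\omega(h)$ gives a bound, independent of $\omega$, on the distance between $g$ and $h$. Probabilities and integrals in $\omega$ will refer to the normalised $G$-invariant measure on $\Sigma/\Gamma$.

Proposition \ref{data}, applied to $\Gamma$ as a subgroup of itself, gives a $\Gamma$-invariant integral projection system on a set $\mathcal Y$. It has a ray, built as in the proof of Theorem \ref{fi}. So its projection complex $X$ is an unbounded quasi-tree on which $\Gamma$ acts acylindrically. Fix a vertex $o$ and put $o_\omega(g)=\phi_\omega(g)o$.

For $x,y\in\mathcal Y$ define
\[q(x,y)=\sum_{p\in I(x,y)}\big(\delta_{(p,\pi_p(y))}-\delta_{(p,\pi_p(x))}\big)\in\ell^2(\mathcal Y\times\Z).\]
This is antisymmetric and $\Gamma$-equivariant, with $\|q(x,y)\|^2=2|I(x,y)|$. Around a triangle the non-central terms cancel, so by Lemma \ref{central}
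\begin{equation}\label{nine}
\|q(x,y)+q(y,z)+q(z,x)\|\leq6\sqrt2<9.
\end{equation}
Write $q_\omega(g,h)=q(o_\omega(g),o_\omega(h))$.

We now induce to $G$, as in \cite{ms}. Let $\mathcal H$ be the Hilbert space of $\Gamma$-equivariant maps $\Sigma\to\ell^2(\mathcal Y\times\Z)$ which are square integrable over $\Sigma/\Gamma$. By Proposition \ref{data} (i) it embeds in a finite sum of copies of $L^2(\Sigma)$, hence in a multiple of the regular representation of $G$. Define $b:G\to\mathcal H$ by $b(g)(\omega)=q_\omega(1,g)$. Then
\[\|b(gh)-b(g)-g\,b(h)\|\leq9,\qquad b(g^{-1})=-g^{-1}b(g).\]

Let $(Z_n)$ be the random walk on $G$ whose steps are uniform in the generating set. It is independent of $\omega$, and $\Ex$ denotes expectation over the walk. By Kesten's theorem its averaging operator has norm $\rho<1$ in the regular representation. We first show that it makes linear progress in $X$; compare \cite{gs}, where this is proved for individual quasi-isometries under further hypotheses.

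\begin{lemma}\label{drift}
There are $c>0$ and an integer $\lambda\geq1$ such that $\Ex\|b(Z_n)\|^2\geq cn$ whenever $\lambda$ divides $n$.
\end{lemma}
\begin{proof}
Put $v_j=\Ex\,b(Z_j)$. Then $\|v_{j+1}\|\leq\|v_1\|+\rho\|v_j\|+9$, so the $v_j$ are bounded in $\mathcal H$. Given $j$ and $T$, call $g\in G$ {\bf good} for $\omega$ if the vector $v_j(g^{-1}\omega)=\Ex\,q_\omega(g,gZ_j)$ has norm at most $T$.

Choose a finite $\Phi\subset\Gamma$ with $V\subseteq\Phi U$. By Chebyshev's inequality we can fix $T$, independently of $j$, so that the $\Gamma$-invariant set of $\omega$ for which $1$ is not good occupies at most a third of $V$. As $X$ is unbounded, we can then choose $\gamma\in\Gamma$ with
\[\|q(fo,\gamma f'o)\|\geq2T+37\quad\mbox{for all }f,f'\in\Phi.\]

For $\omega\in V$ let $h\in G$ be the element with $h^{-1}\gamma^{-1}\omega\in V$. Its length is at most some constant $\lambda\geq1$, and $\omega\mapsto h^{-1}\gamma^{-1}\omega$ is a measure preserving bijection of $V$. Also $\phi_\omega(1)\in\Phi$ and $\phi_\omega(h)\in\gamma\Phi$. Thus the following holds with $g=1$ on at least a third of $V$:

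\smallskip
\noindent$(*)$ there is $h$ of length at most $\lambda$ such that $g$ and $gh$ are good and $\|q_\omega(g,gh)\|\geq2T+37$.
\smallskip

\noindent This condition is $\Gamma$-invariant. So for each $g$ it holds with probability at least some $c_1>0$, which is independent of $g$ and $j$.

For fixed $\omega$, consider the martingale
\[M_i=\Ex\big[q_\omega(1,Z_n)\mid Z_0,\ldots,Z_{i\lambda}\big].\]
Put $j=n-(i+1)\lambda$. If $Z_{i\lambda}=g$ and $Z_{(i+1)\lambda}=gh$, then (\ref{nine}) shows that $M_{i+1}$ is within 18 of
\[q_\omega(1,g)+q_\omega(g,gh)+\Ex\,q_\omega(gh,ghZ_j).\]
When $(*)$ holds, the values of $M_{i+1}$ for the increments $h$ and $1$ therefore differ by at least 1. Each of these increments has probability at least some $c_2>0$. So the conditional variance of $M_{i+1}$ is at least $c_2/2$. Martingale differences are orthogonal, and integrating over $\omega$ gives $\Ex\|b(Z_n)\|^2\geq c_1c_2n/(2\lambda)$.
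\end{proof}

In particular $b$ is unbounded. The next proof is the argument against inner amenability of Chifan, Sinclair and Udrea \cite{csu}.

\begin{lemma}\label{conj}
The normal subgroup $N$ of elements of $G$ with finite conjugacy class is finite. There is $\rho_1<1$ such that for all $k,k'\notin N$, the probability that $Z_n^{-1}kZ_n=k'$ is at most $\rho_1^n$.
\end{lemma}
\begin{proof}
Suppose that $G$ has a conjugation invariant mean $\mathfrak m$ which vanishes on finite sets. For $k'=hkh^{-1}$ we have
\begin{equation}\label{cj}
\big\|b(k')-h\,b(k)-\big(b(h)-k'b(h)\big)\big\|\leq18.
\end{equation}
Thus $\mathfrak m_\infty(A)=\lim_{r\to\infty}\mathfrak m(A\cap\{\|b\|>r\})$ is also conjugation invariant.

Let $\ell^\infty(G)$ act by multiplication on a multiple of $\ell^2(G)$ containing $\mathcal H$. By (\ref{cj}), the positive functional
\[f\mapsto\int\frac{\langle f\,b(k),b(k)\rangle}{\|b(k)\|^2}\,d\mathfrak m_\infty(k)\]
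is translation invariant. As $G$ is non-amenable, $\mathfrak m_\infty=0$. Hence for some $r$ the set $A=\{\|b\|\leq r\}$ has mass greater than $1/2$.

For any $h$ there are now infinitely many $k\in A$ with $k'\in A$. For these, $\|b(h)-k'b(h)\|\leq2r+18$. Matrix coefficients of the regular representation tend to zero, so $\sqrt2\|b(h)\|\leq2r+18$. This contradicts the unboundedness of $b$, so there is no such mean.

If $N$ were infinite, a limit of uniform measures on distinct finite conjugacy classes would be such a mean. So would any conjugation invariant mean on $G\setminus N$. Therefore $N$ is finite and the action on $G\setminus N$ is non-amenable. By Kesten's criterion the averaging operator on $\ell^2(G\setminus N)$ has norm less than 1.
\end{proof}

The {\bf overlap} of two geodesics in $X$ is the larger of the diameters of their nearest point projections to each other. Given $\omega$, a {\bf chord} of an edge path in $G$ is a geodesic in $X$ joining the images of its endpoints under $o_\omega$. Edge paths are allowed to pause. The next lemma is a quasi-tree version of an argument of Sisto \cite{si}.

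\begin{lemma}\label{contact}
There are a constant $s_0$ and a function $\psi$, independent of $\omega$, with the following property. Suppose that edge paths $\alpha,\alpha'$ in $G$ have chords with overlap at least $(m+2)s_0$. Then there are strictly increasing times $t_0,\ldots,t_m$ and strictly monotone times $t_0',\ldots,t_m'$ such that, for $i<m$ and any $T$,
\[|t_{i+1}-t_i|\leq T\mbox{ and }|t'_{i+1}-t'_i|\leq T\quad\Longrightarrow\quad d\big(\alpha(t_i),\alpha'(t_i')\big)\leq\psi(T).\]
\end{lemma}
\begin{proof}
The images of edge paths have uniformly bounded jumps in the quasi-tree $X$. So such an image passes uniformly close to every point of any chord. For large $s_0$ we can choose points $z_0,\ldots,z_m$ in order on the chord of $\alpha$, spaced $s_0$ apart and uniformly close to the chord of $\alpha'$.

For a suitable constant $r$, let $t_i$ and $t_i'$ be the first times at which the two images come within $r$ of $z_i$. Take $s_0$ large compared with $r$. Applying the first observation to initial subpaths shows that these times are monotone as claimed.

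Write $\gamma,\gamma u$ for the images under $\phi_\omega$ of $\alpha(t_i),\alpha(t_{i+1})$, and similarly $\gamma',\gamma'u'$ for $\alpha'$. If the time gaps are at most $T$, then $u$ and $u'$ lie in a finite set depending only on $T$. The element $f=\gamma^{-1}\gamma'$ satisfies
\[d(o,fo)\leq2r,\qquad d(uo,fu'o)\leq2r,\]
while $d(o,uo)\geq s_0-2r$. If $s_0$ is large enough, acylindricity allows only finitely many such $f$ for each $u,u'$. This bounds the distance from $\gamma$ to $\gamma'$, and hence from $\alpha(t_i)$ to $\alpha'(t_i')$.
\end{proof}

\begin{lemma}\label{small}
Let $\eps>0$. With probability tending to 1 as $n\to\infty$, the path $Z=(Z_0,\ldots,Z_n)$ has the following property. For all $\omega$ and all $h,h'\in G$ with $h^{-1}h'\notin N$, any chords of $hZ$ and $h'Z$ have overlap at most $\eps n$.
\end{lemma}
\begin{proof}
Suppose that the property fails, and put $k=h^{-1}h'$. For large $n$, Lemma \ref{contact} applies with $m\geq\eps_1n$, where $\eps_1=\eps/(2s_0)$. For at least half of the indices $i$, both time gaps are at most $4/\eps_1$. Let $B$ be the ball in $G$ of radius $\psi(4/\eps_1)$. We obtain three pairs of times $(t_i,t_i')$, renumbered $i=1,2,3$, such that
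\[Z_{t_i}\in kZ_{t_i'}B,\qquad t_{i+1}-t_i\geq\eps_1n/5,\]
and the $t_i'$ are monotone. Consequently, for $i=1,2$,
\begin{equation}\label{eqn}
Z_{t_i}^{-1}Z_{t_{i+1}}\in B\,Z_{t_i'}^{-1}Z_{t'_{i+1}}\,B.
\end{equation}

Suppose first that, for some $i$, the two time intervals in (\ref{eqn}) have symmetric difference of size at least $\sqrt n$. Then some $\sqrt n/2$ consecutive steps occur on only one side of (\ref{eqn}). Given all the other steps, (\ref{eqn}) confines their product to a set of size $|B|^2$. Summing over all choices of times, this case has probability at most $(n+1)^4|B|^2\rho^{\sqrt n/2}$, which tends to zero.

Otherwise, for both values of $i$, the endpoints of the two intervals agree to within $\sqrt n$. If the $t_i'$ were decreasing, then $t_2'$ would be within $\sqrt n$ of both $t_1$ and $t_3$, which is impossible for large $n$. So $|t_i-t_i'|\leq\sqrt n$ for all $i$. The elements $Z_{t_i}^{-1}kZ_{t_i}$ then lie outside $N$ and have length $O(\sqrt n)$. The first is conjugated to the second by the steps between $t_1$ and $t_2$. There are $e^{O(\sqrt n)}$ choices for these two elements and times. By Lemma \ref{conj} this case has probability at most $e^{O(\sqrt n)}\rho_1^{\eps_1n/5}$, which also tends to zero.
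\end{proof}

\section{Uniform measure equivalence}

\begin{thm}\label{umethm}
If $G$ and $\Gamma$ are uniformly measure equivalent and $\Gamma$ is acylindrically hyperbolic, then so is $G$.
\end{thm}
\begin{proof}
We continue with the notation of Section 6. Fix $\eps>0$ and let $n$ be a large multiple of $\lambda$. By Proposition \ref{bbfs} (iii) we have $\|q(x,y)\|^2\leq4d(x,y)$. So by Lemma \ref{drift}, the distance $d(o_\omega(1),o_\omega(Z_n))$ has mean at least $cn/4$. This distance is always $O(n)$. Hence, with probability bounded away from zero, $g=Z_n$ satisfies
\begin{equation}\label{long}
\int d(o_\omega(1),o_\omega(g))\,d\omega\geq cn/8.
\end{equation}
Fix a path $Z$ which satisfies both (\ref{long}) and the conclusion of Lemma \ref{small}. For large $n$ we have $g\notin N$.

Put $\Omega=G/N$ and let $G$ act on the lines over $\Omega$ by $h(p,t)=(hp,t)$. Independently of $\omega$ and of each other, choose uniformly random representatives $\bar p\in G$ of the finite cosets $p\in\Omega$. Let $A_p$ be the set of vertices lying on geodesics from $o_\omega(\bar p)$ to $o_\omega(\bar pg)$. Give it the coordinate which is the distance from $o_\omega(\bar p)$.

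By Lemma \ref{small}, these sets satisfy the hypotheses of Lemma \ref{std} with $S=\Omega$ and $B=\eps n+O(1)$. We obtain a random integral projection system with constant $\theta=C(\eps n+1)$. Here $C$ is independent of $\eps$, $n$ and the random choices, and we may take it as large as we like.

Let $\nu$ be the law of the associated labelling (\ref{lab}). The construction is canonical and uses only countable operations, so it is measurable and $\nu$ is a $G$-invariant probability measure. It has weight 1, and its defect is at most $D=45\theta$ by Lemma \ref{start}.

We check that $\nu$ has compact support. All exponents in (\ref{lab}) are bounded in terms of $n$. Suppose that $p\in I(x,y)$. Then the projections of $o_\omega(\bar x)$ and $o_\omega(\bar y)$ to $A_p$ have coordinates at least $\theta/2$ apart. For large $C$ we can therefore apply Lemma \ref{contact}, with $m=1$, to the path $\bar pZ$ and a shortest path from $\bar x$ to $\bar y$. This puts $p$ in a finite set depending only on $x$, $y$ and $n$. So $Q(x,y)$ takes finitely many values, and $\nu$ is a mixture.

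The final point of $A_p$ is a uniformly bounded distance from the initial point of $A_{pg}$. For large $C$ this has two consequences. First, $d_r(p,pg)\leq3\theta$ for every other $r\in\Omega$, so that the pair $(p,pg)$ is straight for $\nu$. Second,
\[\pi_p(pg)-\pi_p(pg^{-1})\geq2d(o_\omega(\bar p),o_\omega(\bar pg))-3\theta.\]
By (\ref{long}) and invariance we get
\[\bar\pi_p(pg)-\bar\pi_p(pg^{-1})\geq cn/4-3\theta.\]
If we take $\eps$ small and then $n$ large, this exceeds $3(D+1)$.

Now apply Theorem \ref{avg}. By part (ii), the sequence $N,gN,g^2N,\ldots$ is a ray in the resulting $G$-invariant projection system. The point stabilisers all equal the finite group $N$, and $G$ is non-amenable. So $G$ is acylindrically hyperbolic by Corollary \ref{crit}.
\end{proof}

\begin{cor}\label{lat}
Suppose that the finitely generated groups $G$ and $\Gamma$ are uniform lattices in the same locally compact second countable group, or that they act properly and cocompactly by isometries on the same proper geodesic space. Then $G$ is acylindrically hyperbolic if and only if $\Gamma$ is.
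\end{cor}
\begin{proof}
In the first case let $\Sigma$ be the ambient group with its Haar measure, which is bi-invariant since there is a lattice. Let $\Gamma$ act on the left and $G$ on the right. Relatively compact Borel fundamental domains satisfy Definition \ref{ume}, so Theorem \ref{umethm} applies.

In the second case, both groups map with finite kernel onto uniform lattices in the isometry group of the space. Finite kernels do not affect acylindrical hyperbolicity \cite[Lemma 1]{moe}, so we are back in the first case.
\end{proof}

\end{document}
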